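\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\ep}{\epsilon}
\newcommand{\sj}{{\mathsf j}}
\renewcommand{\Re}{{\mathrm{Re}}\,}
\renewcommand{\Im}{{\mathrm{Im}}\,}

\begin{document}

\title[Annihilation of colliding solitons]{Annihilation of colliding solitons for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the outcome of a fast collision of two ground state solitons for the $L^2$-critical nonlinear Schr\"odinger equation in any dimension. Both solitons are destroyed: the solution which is a pure two-soliton at $t=-\infty$ is global and scatters to a free wave at $t=+\infty$. The solitons disperse on a time scale proportional to their relative speed $|v|$. The same happens to the orbitally stable solitons of every subcritical power within $c|v|^{-2}$ of the critical one, and the order of this window is optimal.
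\end{abstract}

\maketitle

\section{Introduction}

This paper describes, for all times, what happens to two solitons of the focusing nonlinear Schr\"odinger equation that meet at a high relative speed $|v|$. A fast collision is brief, and it deforms each soliton only by $O(|v|^{-1})$. We show that, at and near the $L^2$-critical power, this is nevertheless enough to destroy both of them. There is no collapse and no remnant: the entire mass is converted into radiation. In particular, this is the fate of two Townes solitons of the cubic equation in the plane, and of two solitons of the quintic equation on the line.

Fast collisions were studied by Abou Salem, Fr\"ohlich and Sigal \cite{AFS}, whose work is our starting point. They proved that stable solitons keep their shape for a time of order $\log|v|$, also in a slowly varying potential. In one dimension, Perelman \cite{Pe} described the collision of a soliton with a small one over a long time interval, and Moutinho \cite{Mo} treated slow, almost elastic collisions of equal solitons. For the quartic KdV equation, Martel and Merle \cite{MM2} proved that a large and a small soliton survive their collision, up to a small nonzero defect. In each of these results at least one soliton persists.

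Solutions that converge to a sum of solitons in one time direction go back to Merle \cite{Me} in the critical case; see \cite{MM1,CLC} for other powers, \cite{CSZ} for uniqueness, and \cite{MR,SW} for strongly interacting bubbles of critical equations. These works do not follow the solution through the collision. The closest analogue of our result is the theorem of Jendrej and Lawrie \cite{JL} that a pure two-bubble equivariant wave map scatters in the opposite time direction. Scattering solutions near a single critical blow-up solution were found in \cite{MRS}. To our knowledge, the annihilation of two colliding solitons has not been proved before for a nonlinear Schr\"odinger equation.

\subsection{Description of the problem}

Let $N\ge1$ and $p_c=1+4/N$. The equation is
\begin{equation}\label{NLS}
i\partial_t\psi=-\Delta\psi-f(\psi),\qquad f(\psi)=|\psi|^{p-1}\psi,\qquad x\in\bbR^N,
\end{equation}
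with $p\le p_c$ close to $p_c$. Let $Q_\mu$ be the positive radial solution of $-\Delta Q+\mu Q=Q^p$. It is orbitally stable when $p<p_c$ \cite{CL}.

Fix a compact interval $I_0\subset(0,\infty)$ and a number $a_0$. For $j=1,2$ let $\mu_j\in I_0$, $|a_j|\le a_0$ and $\gamma_j\in\bbR$. Put $k_1=-k_2=ke_1$, $q_j=Q_{\mu_j}$, and
\[
(\cG_j(t)u)(x)=e^{i(k_j\cdot x-k^2t+\mu_jt+\gamma_j)}u(x-a_j-2k_jt),\qquad R_j=\cG_jq_j .
\]
The solitons $R_1,R_2$ collide near $t=0$ with relative speed $|v|=4k$. Up to the symmetries of (\ref{NLS}), any two solitons with different velocities have this form. Their sizes, phases and impact parameter are arbitrary.

There is $c>0$ such that, for large $k$, exactly one solution of (\ref{NLS}) satisfies
\begin{equation}\label{incoming}
\|\psi(t)-R_1(t)-R_2(t)\|_{H^1}=O(e^{-ck|t|}),\qquad t\to-\infty ;
\end{equation}
see Proposition \ref{pr:coll}. We call it the \emph{incoming two-soliton}. It takes values in $\Sigma=\{u\in H^1:xu\in L^2\}$.

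\subsection{Main result}

\begin{theorem}\label{th:main}
There are positive constants $v_*,c_*,C_*$, depending only on $N$, $I_0$ and $a_0$, with the following property. If
\[
|v|\ge v_*\qquad\text{and}\qquad 0\le p_c-p\le c_*|v|^{-2},
\]
then the incoming two-soliton $\psi$ is global, and there is $\psi_+\in\Sigma$ such that
\[
\lim_{t\to+\infty}\|e^{-it\Delta}\psi(t)-\psi_+\|_\Sigma=0 .
\]
Moreover, for all $t\ge1$,
\begin{equation}\label{life}
C_*^{-1}\le\Big(1+\frac t{|v|}\Big)^{N(p-1)/2}\int|\psi(t,x)|^{p+1}dx\le C_* .
\end{equation}
\end{theorem}

Thus, for $p=p_c$, every sufficiently fast collision annihilates both solitons, and their lifetime after the collision is of order $|v|$. The range of powers cannot be enlarged beyond a constant factor:

\begin{theorem}\label{th:sharp}
There are $p_0<p_c$ and $C^*,c>0$ with the following property. Let $p_0\le p\le p_c-C^*|v|^{-2}$, $\mu_1=\mu_2\in I_0$, $a_1=a_2=0$ and $\gamma_2=\gamma_1+\pi$. Then the incoming two-soliton satisfies $\int|\psi(t)|^{p+1}\ge c$ for all $t\ge1$. In particular, it does not scatter.
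\end{theorem}

The proof of Theorem \ref{th:main} has three parts. First, each soliton leaves the collision with a deformation of order $|v|^{-1}$, while the mass exchanged between the two is only $o(|v|^{-2})$ (Proposition \ref{pr:coll} and Lemma \ref{lm:one}). Second, the deformation always radiates (Proposition \ref{pr:lin}), so each soliton loses a mass of order $|v|^{-2}$ and does not regain it (Proposition \ref{pr:rad}). Third, what remains of each soliton lies strictly below the Gagliardo--Nirenberg threshold. A localized form of that inequality and the pseudo-conformal law then force it to spread (Proposition \ref{pr:apriori} and Sect.~\ref{sec:proof}).

Several tools are borrowed. The functional $\cE$ of Sect.~\ref{sec:almost} is a variant of the monotone quantity of Martel, Merle and Tsai \cite{MMT}. Bounding the current by the energy of a function of critical mass is an idea of Banica \cite{Ba}. The treatment of the zero modes is Weinstein's \cite{W2}, and the last step of Sect.~\ref{sec:proof} follows Cazenave and Weissler \cite{CW}. Computing the effect of a fast collision by averaging is standard in formal perturbation theory \cite{KM}. No spectral hypothesis is made.

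\begin{remark}
Let $m(\mu)=\frac12\|Q_\mu\|_{L^2}^2$. Then $m'(\mu)$ is comparable to $p_c-p$. So Theorem \ref{th:main} says that two \emph{orbitally stable} solitons annihilate whenever $v_*\le|v|\le c\,m'(\mu)^{-1/2}$, and Theorem \ref{th:sharp} shows that the exponent $1/2$ is optimal. The theorem of \cite{AFS} also requires the speed to be large in terms of $1/m'(\mu)$. Our result shows that persistence for all times fails without a condition of this kind.
\end{remark}

\begin{remark}
For $p=p_c$ the mass of $\psi$ is twice the threshold below which all solutions scatter \cite{Do}. Since scattering is an open condition in $L^2$ in this case, all data close enough to $\psi(t_0)$ are annihilated as well. We do not treat slow collisions or external potentials, and we prove survival only for the symmetric configuration of Theorem \ref{th:sharp}.
\end{remark}

Section \ref{sec:basic} collects identities and inequalities. Section \ref{sec:lin} concerns the linearized equation, and Section \ref{sec:coll} the collision itself. Sections \ref{sec:almost} and \ref{sec:control} control the solution afterwards. The two theorems are proved in Sections \ref{sec:proof} and \ref{sec:sharp}.

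\subsection{Notation}
\begin{itemize}
\item $\|\cdot\|$ is the $L^2$-norm, $\|\cdot\|_r$ is the $L^r$-norm, and $\langle u,v\rangle=\Re\int u\bar v$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$, $x=(x_1,x_\perp)$ and $j'=3-j$. The real differential of $f$ is $f'$.
\item $\ep=1/k$, and
\[
\nu=\tfrac N2(p_c-p),\qquad \sigma=\tfrac{2-\nu}{p+1},\qquad \beta=\tfrac{p-1+\nu}2,\qquad \delta=\min(1,p-1).
\]
Note that $N(p-1)/2=2-\nu$. We always take $p\in[p_0,p_c]$ with $p_0$ close to $p_c$, so that $\nu\le1$.
\item $J=x+2it\nabla$, and $S(I)=L^\infty(I;L^2)\cap L^{2/\sigma}(I;L^{p+1})$ is a Strichartz space.
\item A sequence of parameters is \emph{admissible} if $k\to\infty$, $\nu=o(\ep^2)$, and $\mu_j,a_j$ converge. We suppress its index.
\end{itemize}

\section{Conservation laws and basic inequalities}\label{sec:basic}

We use the standard Cauchy theory \cite{Ca}. In particular, regularity in $\Sigma$ and $H^2$ persists as long as the $S$-norm is finite. The mass $\|\psi\|^2$, the momentum $\int\sj$, where $\sj=\Im\bar\psi\nabla\psi$, and the energy
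\[
E(\psi)=\int|\nabla\psi|^2-\tfrac2{p+1}|\psi|^{p+1}
\]
are conserved. Locally, $\partial_t|\psi|^2=-2\nabla\cdot\sj$, and for $\varphi=\varphi(x_1)$,
\begin{equation}\label{mom}
\frac d{dt}\int\varphi\,\sj_1=\int\varphi'\Big(2|\partial_1\psi|^2-\tfrac{p-1}{p+1}|\psi|^{p+1}\Big)-\tfrac12\varphi'''|\psi|^2 .
\end{equation}
The pseudo-conformal law reads
\begin{equation}\label{conf}
\frac d{dt}(t^2\cC)=-\frac{2\nu t}{p+1}\int|\psi|^{p+1},\qquad \cC=\frac{\|J\psi\|^2}{4t^2}-\frac2{p+1}\int|\psi|^{p+1}.
\end{equation}
For a real vector field $B$,
\begin{equation}\label{dia}
\|(\nabla-iB)\psi\|^2=\|\nabla|\psi|\|^2+D(B),\qquad D(B):=\int_{\psi\ne0}\frac{|\sj-B|\psi|^2|^2}{|\psi|^2}.
\end{equation}

The ground state is unique and nondegenerate \cite{Kw,W2}. It depends continuously on $(p,\mu)$, decays exponentially with uniform constants, and satisfies $|\nabla Q_\mu|\le CQ_\mu$. With $m_*=\|Q_1\|^2$, scaling and the Pohozaev identity give
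\begin{equation}\label{scal}
\|Q_\mu\|^2=\mu^{\nu/(p-1)}m_*,\qquad E(Q_\mu)=-\tfrac\nu{2-\nu}\|\nabla Q_\mu\|^2 .
\end{equation}
The sharp Gagliardo--Nirenberg inequality \cite{W1} is
\[
\tfrac2{p+1}\|u\|_{p+1}^{p+1}\le\tfrac2{2-\nu}(\|u\|^2/m_*)^\beta\|\nabla Q_1\|^\nu\|\nabla u\|^{2-\nu}.
\]
For any $\lambda>0$, Young's inequality gives $X^{2-\nu}\le\lambda^\nu(\frac{2-\nu}2X^2+\frac\nu2\lambda^{-2})$. Hence
\begin{equation}\label{GN}
E(u)\ge(1-\kappa)\|\nabla u\|^2-\kappa\nu\lambda^{-2},\qquad \kappa=(\|u\|^2/m_*)^\beta(\lambda\|\nabla Q_1\|)^\nu .
\end{equation}
Applying the Gagliardo--Nirenberg inequality to $e^{-i|x|^2/4t}u$ gives
\begin{equation}\label{disp}
\|u\|_{p+1}\le C|t|^{-\sigma}\|u\|^{1-\sigma}\|Ju\|^\sigma .
\end{equation}
We also need a weighted version, of the type used in \cite{OT}. Its proof is in the Appendix.

\begin{lemma}\label{lm:wGN}
Let $0\le\theta\le1$ be Lipschitz and $0\le u\in H^1$. Put $n=\int_{\theta>0}u^2$ and $Y^2=\|\theta\nabla u\|^2+\|u\nabla\theta\|^2$. Then, for all $\lambda>0$,
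\[
\int\theta^2u^{p_c+1}\le Cn^{2/N}Y^2,\qquad \int\theta^2u^{p+1}\le Cn^\beta\lambda^\nu(Y^2+\nu\lambda^{-2}).
\]
\end{lemma}

\section{The linearized equation}\label{sec:lin}

For $q=Q_\mu$ let $\cL=-\Delta+\mu-f'(q)$. It acts as $L_+=-\Delta+\mu-pq^{p-1}$ on real parts and as $L_-=-\Delta+\mu-q^{p-1}$ on imaginary parts.

\subsection{Zero modes}
Let $q_s=\frac2{p-1}q+y\cdot\nabla q$, and let $\tilde q$ be the radial solution of $L_+\tilde q=|y|^2q$. Let $\mathcal Y$ be the family of exponentially decaying functions
\[
iq,\quad q_s,\quad i|y|^2q,\quad \tilde q,\quad \partial_lq,\quad iy_lq\qquad(1\le l\le N).
\]
The operator $-i\cL$ acts on them by
\begin{equation}\label{nil}
\begin{gathered}
\tilde q\mapsto-i|y|^2q,\qquad i|y|^2q\mapsto-4q_s+O(\nu)q,\qquad q_s\mapsto2i\mu q,\qquad iq\mapsto0,\\
iy_lq\mapsto-2\partial_lq,\qquad\partial_lq\mapsto0 .
\end{gathered}
\end{equation}
Up to the term $O(\nu)q$, this is a matrix whose fourth power vanishes. Weinstein's coercivity estimate (\cite{W2}; see also \cite[Sect.~1]{MR}) states that, for $p=p_c$,
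\begin{equation}\label{coer}
\langle\cL W,W\rangle\ge c\|W\|_{H^1}^2-C\sum_{Y\in\mathcal Y}\langle W,iY\rangle^2 .
\end{equation}
By continuity it also holds for $p$ near $p_c$.

\subsection{Emission of radiation}
In this subsection $p=p_c$. For $\alpha_1,\alpha_2\ge0$ put
\[
H(\alpha_1,\alpha_2)=\frac1{2\pi}\int_0^{2\pi}\big[f(\alpha_1+\alpha_2e^{i\vartheta})-f(\alpha_1)\big]d\vartheta ,
\]
and define
\[
A_j(y)=\frac14\int_\bbR H\big(q_j(y),\,q_{j'}(y+a_j-a_{j'}+\tau e_1)\big)\,d\tau .
\]
The function $A_j$ is real and even in $y_1$. Both $H$ and $\partial_2H$ vanish at $\alpha_1=0$, and $f'$ is locally H\"older continuous with exponent $\delta$. So, on bounded sets,
\begin{equation}\label{Hb}
|H|\le C\alpha_1\alpha_2^\delta,\qquad|\partial_1H|\le C\alpha_2^\delta,\qquad|\partial_2H|\le C\alpha_1^\delta .
\end{equation}
Hence $A_j$ and $\nabla A_j$ decay exponentially. Let $z_j$ solve
\begin{equation}\label{zj}
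i\partial_tz_j=\cL z_j,\qquad z_j(0)=iA_j,
\end{equation}
where $\cL$ is taken at $q_j$. Then $z_j(t)$ is even in $y_1$.

We test $z_j$ against free waves $\zeta(t)=e^{it(\Delta-\mu_j)}\phi$ with $\hat\phi\in C_c^\infty(\bbR^N\setminus\{0\})$. For such a wave there are $0<c_0<C_0$ such that, for $t\ge1$,
\begin{equation}\label{zeta}
\begin{gathered}
\|\zeta(t)\|_{p+1}\le Ct^{-\sigma},\\
\zeta=O((t+|y|)^{-\infty})\quad\text{outside }\mathcal A_t=\{c_0t\le|y|\le C_0t\}.
\end{gathered}
\end{equation}

\begin{proposition}\label{pr:lin}
There is $\phi$ as above such that $\langle z_j(t),\zeta(t)\rangle$ has a nonzero limit as $t\to+\infty$.
\end{proposition}

{\it Proof}. We drop the index $j$ from $A,z,q,\mu$.

\emph{The case $N\ge2$.} Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$. We claim that $\Pi_\ell A\ne0$ for infinitely many $\ell$. Put $\Phi=A/q$. By (\ref{Hb}), $|\Phi(y)|\le Ce^{-c|y_\perp|}$. Since $\partial_1H(0,\alpha_2)=\frac{p+1}2\alpha_2^{p-1}$,
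\[
\lim_{R\to\infty}\Phi(Re_1)=\frac{p+1}8\int_\bbR q_{j'}^{p-1}(a_j-a_{j'}+\tau e_1)\,d\tau>0 .
\]
Thus the functions $\omega\mapsto\Phi(R\omega)$ on the unit sphere converge pointwise to a discontinuous function. They cannot all lie in a finite-dimensional space of polynomials, which proves the claim.

Fix a large $\ell$ with $\Pi_\ell A\ne0$. The projection $\Pi_\ell$ commutes with $\cL$, and we replace $z$ by $\Pi_\ell z$. On the range of $\Pi_\ell$ we have $\|\nabla u\|\ge\ell\|u/|y|\|$. So the conserved form $\langle\cL u,u\rangle$ is equivalent to $\|u\|_{H^1}^2$ there, and $z$ is bounded in $H^1$. The function $\cL^{-1}(iz)$ solves the same equation as $z$, so its $H^1$-norm is bounded below. Hence $\inf_t\|z(t)\|_{H^{-1}}>0$.

The Morawetz identity with weight $b=\langle y\rangle$ is
\begin{multline*}
\frac d{dt}\Im\int\bar z\,\nabla b\cdot\nabla z=2\int\nabla^2b(\nabla z,\nabla\bar z)-\frac12\int\Delta^2b\,|z|^2\\
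+\int\nabla b\cdot\nabla q^{p-1}\big(p(\Re z)^2+(\Im z)^2\big).
\end{multline*}
The Hessian of $b$ is nonnegative, and equals $\langle y\rangle^{-1}$ on angular directions. So the right side is at least $(2\ell^2-C)\int\langle y\rangle^{-3}|z|^2$. Therefore
\[
\int_0^\infty\|\langle y\rangle^{-3/2}z\|^2dt\le C\|z(0)\|_{H^1}^2 .
\]
The same bound holds for free waves in the range of $\Pi_\ell$. By Duhamel's formula and the Cauchy--Schwarz inequality, $e^{-it(\Delta-\mu)}z(t)$ converges in $H^{-1}$. Its limit $z_+$ is nonzero. Choose $\phi$ with $\langle z_+,\phi\rangle\neq0$ and replace it by $\Pi_\ell\phi$.

\emph{The case $N=1$.} Now $p=5$ and $H=6\alpha_1^3\alpha_2^2+3\alpha_1\alpha_2^4$. So $A=c_1q^3+c_2q$ with $c_1>0$, and $iA$ is not in the real span of $\mathcal Y$. This span is the generalized kernel of $i\cL$. Let $P_s$ be the complementary spectral projection. By \cite[Theorem 2.1]{KS}, for all real $t\ne0$,
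\[
\|e^{-it\cL}P_su\|\le C\|u\|,\qquad\|\langle y\rangle^{-1}e^{-it\cL}P_su\|_\infty\le C|t|^{-3/2}\|\langle y\rangle u\|_1 .
\]
The second bound and Duhamel's formula show that $e^{-it(\Delta-\mu)}P_sz(t)$ converges in $L^2$. The first, applied backwards in time, shows that the limit $z_+$ is nonzero. Choose $\phi$ with $\langle z_+,\phi\rangle\ne0$. The remaining part $(1-P_s)z(t)$ is exponentially localized and grows polynomially, so by (\ref{zeta}) it does not contribute to the limit. $\Box$

\section{The collision}\label{sec:coll}

Write $\psi=R_1+R_2+w$.

\begin{proposition}\label{pr:coll}
For $p\in[p_0,p_c]$ and large $k$, the incoming two-soliton exists, is unique, and belongs to $C((-\infty,1];\Sigma)$. At $t=1$ we have $w=w_1+w_2$ with
\begin{equation}\label{wj}
\|w_j\|+\|(\nabla-ik_j)w_j\|+\|(x-2k_j)w_j\|\le C\ep .
\end{equation}
Along an admissible sequence, for each fixed $T\ge1$, the solution eventually exists up to time $T$, and
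\begin{equation}\label{weak}
\ep^{-1}\cG_j(T)^{-1}w(T)\rightharpoonup z_j(T)\quad\text{weakly in }L^2 .
\end{equation}
Here $z_j$ is the solution of (\ref{zj}) for the limiting parameters.
\end{proposition}

{\it Proof}. \emph{Step 1: vector fields.} We have $(i\partial_t+\Delta)w=-\cF$, where $\cF=f(\psi)-f(R_1)-f(R_2)$. Let $\Gamma$ be one of
\[
\partial_2,\dots,\partial_N,\qquad iJ_1,\dots,iJ_N,\qquad Z=\ep(\partial_t+ik^2).
\]
The operator $Z$ replaces the longitudinal derivative; it exploits the fact that both solitons oscillate in time like $e^{-ik^2t}$. Each $\Gamma$ commutes with $i\partial_t+\Delta$ and satisfies $\Gamma f(\psi)=f'(\psi)\Gamma\psi$. Moreover $|\Gamma R_j|\le C\langle t\rangle\langle x-2k_jt\rangle|R_j|$, uniformly in $k$. Now
\[
\Gamma\cF=f'(\psi)\Gamma w+\sum_j(f'(\psi)-f'(R_j))\Gamma R_j .
\]
For bounded $z$ one has $|z||f'(z+h)-f'(z)|\le C|z|^\delta(|h|+|h|^p)$. With $\omega=e^{-c|x-2k_1t|-c|x-2k_2t|}$, it follows that
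\begin{align*}
|\cF|&\le C(|w|+|w|^p+\omega),\\
|\Gamma\cF|&\le C(1+|w|^{p-1})|\Gamma w|+C\langle t\rangle(|w|+|w|^p+\omega).
\end{align*}
Note that $\|\omega(t)\|\le Ce^{-ck|t|}$.

For an integer $l\ge1$, consider the $H^2\cap\Sigma$ solution with $w(-l)=0$. At that time $\Gamma w=0$, except that $Zw=i\ep\cF$. Since $p\le p_c$, on intervals $I$ of length at most one, the dual Strichartz norm of $|w|^{p-1}u$ is at most $\|w\|_{S(I)}^{p-1}\|u\|_{S(I)}$. So, as long as $w$ is small, Strichartz' estimate on short subintervals gives
\[
\|w\|_{S([t,t+1])}\le C\|w(t)\|+C\int_t^{t+1}e^{-ck|\tau|}d\tau ,
\]
and a similar bound for $\Gamma w$, with an additional term $C\langle t\rangle\|w\|_{S([t,t+1])}$ and the weight $\langle t\rangle$ on the integral. We iterate these bounds. For large $k$, and with a smaller $c$, we obtain uniformly in $l$
\begin{equation}\label{str}
\|w\|_{S([t-1,t])}+\sum_\Gamma\|\Gamma w\|_{S([t-1,t])}\le
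\begin{cases}C\ep e^{-ck|t|},&-l+1\le t\le0,\\ C_T\,\ep,&0\le t\le T .\end{cases}
\end{equation}
The second line holds if $k$ is large depending on $T$.

\emph{Step 2: the longitudinal derivative.} The equation can be written as $(\Delta+k^2)w=-ikZw-\cF$. Dividing by $k+|\nabla|$ gives
\[
\|(|\nabla|-k)w\|\le\|Zw\|+C\|\cF\|_{H^{-1}}\le\|Zw\|+C(\|w\|+\|w\|_{p+1}^p+\|\omega\|).
\]
For $|t|\ge1$, the right side is controlled by (\ref{str}) and (\ref{disp}). In particular $\|w(t)\|_{H^1}\le Ce^{-ck|t|}$ for $t\le-1$.

The difference of two solutions close to $R_1+R_2$ grows in $L^2$ at most by a fixed factor per unit time. For large $k$ this is beaten by $e^{-ck|t|}$. Hence the solutions converge as $l\to\infty$, and the limit is the only solution satisfying (\ref{incoming}). All bounds pass to the limit.

We have $\mathrm{dist}(\xi,\{k_1,k_2\})\le||\xi|-k|+2|\xi_\perp|$. So at $t=1$,
\[
\|\mathrm{dist}(\xi,\{k_1,k_2\})\,\hat w\|\le C\ep .
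\]
Split $w=w_1+w_2$ with smooth multipliers in $\xi_1/k$, supported in $\xi_1\ge-k/2$ and $\xi_1\le k/2$ respectively. Then $\|w_j\|+\|(\nabla-ik_j)w_j\|\le C\ep$. The commutators of these multipliers with $J$ are $O(\ep)$, so $\|Jw_j\|\le C\ep$. Since $J=x-2k_j+2i(\nabla-ik_j)$ at $t=1$, we obtain (\ref{wj}).

\emph{Step 3: the profile.} Let $j=1$; the other case is symmetric. Put $W=\cG_1^{-1}w$ and $\tilde R=\cG_1^{-1}R_2$. Then $i\partial_tW=\cL W-\mathcal I-\mathcal N$, where
\begin{align*}
\mathcal I&=f(q_1+\tilde R)-f(q_1)-f(\tilde R),\\
\mathcal N&=f(q_1+\tilde R+W)-f(q_1+\tilde R)-f'(q_1)W .
\end{align*}
We have $|\mathcal N|\le C(|\tilde R|^\delta|W|+|W|^{1+\delta}+|W|^p)$. So $\ep^{-1}\mathcal N\to0$ in $L^1_{loc}(\bbR^{1+N})$, by (\ref{str}).

In the variable $\tau=4kt$,
\[
\tilde R=e^{i\Theta}q_2(y+a_1-a_2+\tau e_1),\qquad\Theta=-k(2y_1+\tau)+\mathrm{const}+O(\ep\tau),
\]
and $\ep^{-1}dt=d\tau/4$. The function $\mathcal I$ is continuous and periodic in $\Theta$, and it is bounded by a fixed integrable function of $(\tau,y)$. Its mean over $\Theta$ is $H(q_1,|\tilde R|)$. Approximate it by trigonometric polynomials in $\Theta$ and apply the Riemann--Lebesgue lemma. This shows that $\ep^{-1}\mathcal I\to\delta_{t=0}A_1$ in the sense of distributions.

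By (\ref{str}), $\ep^{-1}W$ is bounded in $L^\infty((-\infty,T+1];L^2)$. Any weak limit $z$ vanishes for $t<0$ and solves $i\partial_tz=\cL z-\delta_{t=0}A_1$. Hence $z=z_1$ for $t>0$. For each test function $\phi$, the functions $\langle\ep^{-1}W(t),\phi\rangle$ are equicontinuous on $[1,T+1]$, by the equation. This gives (\ref{weak}). $\Box$

\section{Almost conserved quantities}\label{sec:almost}

From now on $t\ge1$. Put
\[
s=\frac{x_1}{kt},\qquad r=\min_j|x-2k_jt| .
\]
The solitons are located near $s=\pm2$. Let $\chi_1,\chi_2\ge0$ be smooth functions of $s$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ for $s\ge\frac12$, and $\chi_2=1$ for $s\le-\frac12$. Define the masses $M_j=\|\chi_j\psi\|^2$.

Let $h(s)$ be smooth, odd and nondecreasing, with $s\le h(s)<1$ on $[0,1)$ and $h=1$ on $[1,\infty)$. Let $g$ be the even function with $g'=sh'$ and $g=1$ for $|s|\ge1$. For $|s|\le1$,
\begin{equation}\label{gh}
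g-h^2=\int_{|s|}^1h'(\tau)(2h(\tau)-\tau)\,d\tau\ge\tfrac12(1-h^2),\qquad(2h-s)^2\ge h^2 .
\end{equation}
The following functional measures the energy of each soliton in its own rest frame:
\[
\cE=E(\psi)-2k\int h\,\sj_1+k^2\int g|\psi|^2 .
\]
Put $G=E(|\psi|)$ and $X=\|\nabla|\psi|\|$. By (\ref{dia}),
\begin{equation}\label{split}
\cE=G+D_1,\qquad\cC=G+D_2,
\end{equation}
where
\[
D_1=D(khe_1)+k^2\int(g-h^2)|\psi|^2\ge0,\qquad D_2=D(x/2t)\ge0 .
\]
The triangle inequality gives $\|(x-2tkhe_1)\psi\|^2\le8t^2(D(khe_1)+D_2)$. Together with (\ref{gh}), this yields
\begin{equation}\label{var}
\int_{|s|\le1/2}|\psi|^2\le C\ep^2D_1,\qquad\|r\psi\|^2\le Ct^2(D_1+D_2).
\end{equation}

\begin{lemma}\label{lm:der}
For $t\ge1$ and every bounded Lipschitz function $\theta$,
\begin{gather}
\frac{d\cE}{dt}\le\frac Ct\int_{|s|\le1}\Big(|\psi|^{p+1}+\frac{\ep^2}{t^2}|\psi|^2\Big),\qquad\Big|\frac{dM_j}{dt}\Big|\le\frac{C\ep^2}t(D_1D_2)^{1/2},\label{dE}\\
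\Big|\frac d{dt}\|\theta(x/t)\psi\|\Big|\le\frac2t\|\nabla\theta\|_\infty D_2^{1/2}.\label{transport}
\end{gather}
\end{lemma}

{\it Proof}. By (\ref{mom}), the continuity equation and $g'=sh'$,
\[
\frac{d\cE}{dt}=\frac1t\int-4h'\Big|\Big(\partial_1-\frac{ix_1}{2t}\Big)\psi\Big|^2+\frac{2(p-1)}{p+1}h'|\psi|^{p+1}+\frac{h'''}{k^2t^2}|\psi|^2 .
\]
This gives the first bound. The other two follow from
\[
\frac d{dt}\int\theta^2(x/t)|\psi|^2=\frac4t\int(\theta\nabla\theta)(x/t)\cdot\Big(\sj-\frac x{2t}|\psi|^2\Big),
\]
the Cauchy--Schwarz inequality and (\ref{var}). $\Box$

\begin{lemma}\label{lm:one}
At $t=1$ we have $\cC+X+\|r\psi\|\le C$ and
\[
\cE=E(q_1)+E(q_2)+O(\ep^2),\qquad M_j=\|q_j\|^2+O(\ep^2).
\]
Along an admissible sequence, $M_j=\|q_j\|^2+o(\ep^2)$.
\end{lemma}

{\it Proof}. By (\ref{wj}), the $L^2$-norm of $w_1$ on $\{x_1\le k\}$ is $O(\ep^2)$, and so is that of $w_2$ on $\{x_1\ge-k\}$. Consequently
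\begin{equation}\label{mid}
\begin{gathered}
\|w\|+\|(\nabla-ikhe_1)w\|+\|w\|_{p+1}\le C\ep,\\
\|\psi\|_{L^2(|x_1|\le k)}\le C\ep^2,\qquad\|\nabla\psi\|_{L^2(|x_1|\le k)}\le C\ep .
\end{gathered}
\end{equation}
The first assertion follows from (\ref{wj}) and (\ref{mid}). Conservation of mass gives $M_1+M_2=\|q_1\|^2+\|q_2\|^2$. Conservation of momentum gives
\begin{align*}
k(\|q_1\|^2-\|q_2\|^2)&=k\int h|\psi|^2+\Im\int\bar\psi(\partial_1-ikh)\psi\\
&=k(M_1-M_2)+2\sum_j\Im\int\overline{\cG_j^{-1}w}\;\partial_1q_j+O(\ep^2).
\end{align*}
The last sum is $O(\ep)$. Along an admissible sequence it is $o(\ep)$, by (\ref{weak}), because $z_j(1)$ is even in $y_1$. This proves both statements about $M_j$.

Since $M_j=\|q_j\|^2+2\langle R_j,w\rangle+O(\ep^2)$, we also get $\langle R_j,w\rangle=O(\ep^2)$. Finally, expand $\cE$ around $R_1+R_2$, using (\ref{mid}) and the equation for $q_j$:
\[
\cE=\sum_j\big(E(q_j)-2\mu_j\langle R_j,w\rangle\big)+O(\ep^2).\qquad\Box
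\]

\section{Control of the solution after the collision}\label{sec:control}

We work along an admissible sequence, and put
\[
\lambda(t)=1+\ep t .
\]
This will be the size of the solitons. Let $K$ and $\Lambda\ge1$ be large constants, to be chosen in Sect.~\ref{sec:proof}. Constants $c,C$ do not depend on $K$, $\Lambda$, or the member of the sequence. The symbols $o(\cdot)$ may depend on $K$ and $\Lambda$, and are uniform in $t$. All statements hold far enough along the sequence.

Throughout this section we assume that, on an interval $[1,t_*]$ with $t_*\le\ep^{-3}$,
\begin{equation}\label{H}
X\le\frac K\lambda,\qquad\|r\psi\|\le K\lambda,\qquad\cE\le\cE(1)+\ep^2,\qquad|M_j-M_j(1)|\le\ep^{5/2}.
\end{equation}
Then $\lambda^\nu\le2$. By Lemma \ref{lm:one}, (\ref{scal}) and (\ref{conf}),
\begin{equation}\label{upper}
M_j=m_*+o(\ep^2),\qquad\cE\le C\ep^2,\qquad\cC\le Ct^{-2},\qquad G\le C\ep^2\lambda^{-2}.
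\end{equation}
The last bound follows from the previous two and (\ref{split}). We fix $\alpha\in(0,1)$, depending only on $N$, so small that the inequalities
\begin{equation}\label{alpha}
(1+\delta)(1-4\alpha)>1+4\alpha,\qquad(3p+1)\alpha<p-1
\end{equation}
hold at $p=p_c$.

\subsection{Localization of the energy}
Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $[0,1]$ and $\vartheta=\pi/2$ on $[2,\infty)$. For $\lambda\le\varrho\le kt/4$ put
\[
\theta_j=\cos\vartheta(|x-2k_jt|/\varrho),\qquad\theta_0=\sin\vartheta(r/\varrho).
\]
Then $\theta_0^2+\theta_1^2+\theta_2^2=1$ and $\theta_j\le\chi_j$. Define
\begin{gather*}
n(\varrho)=\int_{r\ge\varrho}|\psi|^2,\qquad n_j=\int_{r\ge2\varrho}\chi_j^2|\psi|^2,\\
X_0=\|\theta_0\nabla|\psi|\|,\qquad X_j=\|\nabla(\theta_j|\psi|)\| .
\end{gather*}
Thus $n_1+n_2=n(2\varrho)$. Integration by parts gives
\begin{equation}\label{IMS}
X^2=X_0^2+X_1^2+X_2^2+O(\varrho^{-2}n(\varrho)).
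\end{equation}

\begin{lemma}\label{lm:loc}
There is $n_0>0$ such that, if $n(\varrho)\le n_0$, then
\begin{gather}
\sum_jE(\theta_j|\psi|)+\tfrac12X_0^2\le G+C\varrho^{-2}n(\varrho)+C\nu\lambda^{-2},\label{loc1}\\
E(\theta_j|\psi|)\ge c\,n_jX_j^2-o(\ep^2)\lambda^{-2}\log(e\lambda).\label{loc2}
\end{gather}
\end{lemma}

{\it Proof}. We have $1-\theta_1^{p+1}-\theta_2^{p+1}\le C\theta_0^2$. By Lemma \ref{lm:wGN},
\begin{equation}\label{ext}
\int\theta_0^2|\psi|^{p+1}\le Cn(\varrho)^\beta\big(X_0^2+\varrho^{-2}n(\varrho)+\nu\lambda^{-2}\big).
\end{equation}
For small $n_0$, this and (\ref{IMS}) give (\ref{loc1}). Next, $\|\theta_j\psi\|^2\le M_j-n_j$. So, for $u=\theta_j|\psi|$, the factor in (\ref{GN}) satisfies
\[
\kappa\le1-cn_j+o(\ep^2)\log(e\lambda).
\]
Since $X_j\le CK/\lambda$, we obtain (\ref{loc2}). $\Box$

\begin{proposition}\label{pr:apriori}
{\rm(a)} On $[1,t_*]$,
\begin{equation}\label{Ds}
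D_1\le C\ep^2,\qquad D_2\le t^{-2}\big(C+o(1)\log(e\lambda)\big),\qquad\|r\psi\|\le C\lambda .
\end{equation}
If $K$ is large, the last three inequalities in (\ref{H}) are strict.

{\rm(b)} Fix $b>0$, and let $\varrho=bt$ and $\ep^{-\alpha}\le t\le\min(t_*,\Lambda/\ep)$. Then
\[
n(\varrho)\le C_b\ep^2,\qquad X_0^2+\sum_jn_jX_j^2\le\frac{C_b\ep^2}{\lambda^2},\qquad\int_{r\ge2\varrho}|\psi|^{p+1}\le C_b\ep^{p+1}.
\]
\end{proposition}

{\it Proof}. (a) Take $\varrho=kt/4$. Since $\lambda\le2t$, (\ref{H}) gives $n(\varrho)\le CK^2\ep^2$, and so $\varrho^{-2}n(\varrho)=o(\ep^2)\lambda^{-2}$. Lemma \ref{lm:loc} yields
\[
G\ge\tfrac12X_0^2-o(\ep^2)\lambda^{-2}\log(e\lambda).
\]
With (\ref{split}) and (\ref{upper}), this gives the bounds on $D_1$ and $D_2$, and also $X_0\le C\ep$. The bound on $\|r\psi\|$ follows from (\ref{var}).

On $\{|s|\le1\}$ we have $\theta_0=1$. By (\ref{ext}), $\int_{|s|\le1}|\psi|^{p+1}\le C(K\ep)^{2\beta}\ep^2$. Integrating (\ref{dE}) up to $t\le\ep^{-3}$, we get
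\[
\cE(t)\le\cE(1)+o(\ep^2),\qquad|M_j(t)-M_j(1)|\le C\ep^3 .
\]

(b) Let $\varrho$ be any fixed multiple of $t$. Then $\lambda/\varrho=O(\ep^\alpha)$, and $n(\varrho)=o(1)$ by (\ref{Ds}). Thus $\|\theta_j\psi\|^2\ge m_*/2$, while $\|(x-2k_jt)\theta_j\psi\|\le C\lambda$. The uncertainty principle gives $X_j\ge c/\lambda$. Since $\lambda\le1+\Lambda$, Lemma \ref{lm:loc} and (\ref{upper}) give
\begin{equation}\label{key}
X_0^2+\sum_jn_jX_j^2\le C\ep^2\lambda^{-2}+C\varrho^{-2}n(\varrho).
\end{equation}
Hence $n(2\varrho)\le C\ep^2+C(\lambda/\varrho)^2n(\varrho)$. Iterate this $l$ times, starting from $\varrho=2^{-l}bt$, where $l$ is a fixed integer larger than $1/\alpha$. The result is $n(bt)\le C_b\ep^2$. The second claim now follows from (\ref{key}), and the third from (\ref{ext}), since $2\beta+2\ge p+1$. $\Box$

\subsection{Control of the fluctuation}
Put $V_j=\cG_j^{-1}\psi-q_j$. Let $W_j=\cG_j^{-1}(\theta_j\psi)-q_j$, where $\varrho=kt/4$. Then $V_j=W_j$ for $|y|\le kt/8$, and $V_j$ is bounded in $L^2\cap L^{p+1}$ by a constant depending on $K$. It solves
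\begin{equation}\label{Veq}
i\partial_tV_j=(-\Delta+\mu_j)V_j-\big(f(q_j+V_j)-f(q_j)\big).
\end{equation}

\begin{proposition}\label{pr:fluct}
For $1\le t\le\min(t_*,\ep^{-\alpha})$ we have $\|W_j\|_{H^1}\le C\ep t^3$ and $X\le C$.
\end{proposition}

{\it Proof}. By (\ref{mid}), $\|W_j(1)\|_{H^1}\le C\ep$. By continuity it suffices to argue on an interval where $\sum_j\|W_j\|_{H^1}\le\ep^{1-4\alpha}$, since the conclusion improves this bound.

On the support of $\theta_j$ we have $khe_1=k_j$. So (\ref{dia}), (\ref{loc1}) and (\ref{upper}) give
\[
\sum_jE(q_j+W_j)\le\sum_jE(\theta_j|\psi|)+D_1\le\cE+o(\ep^2)\le C\ep^2 .
\]
Also $\|q_j+W_j\|^2\le M_j\le\|q_j\|^2+\ep^2$ and $E(q_j)=O(\nu)$. We expand $E+\mu_j\|\cdot\|^2$ at its critical point $q_j$ and use (\ref{coer}). This yields
\[
\sum_j\|W_j\|_{H^1}^2\le C\ep^2+C|\mathbf b|^2,\qquad\mathbf b=\big(\langle V_j,iY\rangle\big)_{j,\,Y\in\mathcal Y}.
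\]
We have used that the region $|y|\ge kt/8$ contributes only exponentially small terms to $\mathbf b$.

In (\ref{Veq}), the part beyond the linearization is $O(|V_j|^{1+\delta}+|V_j|^p)$. By (\ref{nil}),
\[
\dot{\mathbf b}=\mathsf M\mathbf b+O(\ep^{(1+\delta)(1-4\alpha)}),\qquad\mathsf M^4=0 .
\]
By (\ref{alpha}), it follows that $|\mathbf b(t)|\le C\ep t^3+Ct^4\ep^{(1+\delta)(1-4\alpha)}\le C\ep t^3$. This proves the bound on $W_j$. The bound on $X$ follows from (\ref{IMS}), since $X_j\le\|\nabla(q_j+W_j)\|$ and $X_0\le C\ep$. $\Box$

\subsection{Persistence of the radiation}
Let $\zeta$ be the free wave with the datum $\phi$ given by Proposition \ref{pr:lin} for the index $j$ and the limiting parameters. We take $c_0$ in (\ref{zeta}) to be the same for $j=1,2$.

\begin{proposition}\label{pr:rad}
Let $\varrho=c_0t/4$ and $\ep^{-\alpha}\le t\le\min(t_*,\Lambda/\ep)$. Then $n_j\ge c\ep^2$ for $j=1,2$.
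\end{proposition}

{\it Proof}. Put $\cB(t)=\langle V_j(t),\zeta(t)\rangle$. By (\ref{Veq}),
\[
\cB'=\langle i(f(q_j+V_j)-f(q_j)),\zeta\rangle .
\]
By Proposition \ref{pr:lin} and (\ref{weak}), there is $c_1>0$ such that, for every large fixed $T$, we eventually have $|\cB(T)|\ge3c_1\ep$. The other soliton contributes only $O(\ep^\infty)$ to $\cB(T)$.

Let $T\le t\le\ep^{-\alpha}$. Then $|f(q_j+V_j)-f(q_j)|\le C(q_j^{p-1}|V_j|+|V_j|^p)$. By (\ref{zeta}), $\|q_j^{p-1}\zeta\|\le Ct^{-5}$, and the region $|y|\ge kt/8$ is negligible. Proposition \ref{pr:fluct} gives
\[
|\cB'|\le C\ep t^{-2}+C(\ep t^3)^p .
\]
By (\ref{alpha}), $\cB$ varies on this interval by at most $C\ep/T+o(\ep)$. We fix $T$ so that this is less than $c_1\ep$.

Now let $\ep^{-\alpha}\le t\le\Lambda/\ep$. In the variable $x$, the annulus $\mathcal A_t$ lies in $\{r\ge2\varrho\}\cap\{\chi_j=1\}$. By (\ref{zeta}), H\"older's inequality and Proposition \ref{pr:apriori}(b),
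\[
|\cB'|\le\|\psi\|_{L^{p+1}(r\ge2\varrho)}^p\|\zeta\|_{p+1}+O(t^{-\infty})\le C\ep^pt^{-\sigma}+O(t^{-\infty}).
\]
The integral of the right side is $O(\Lambda^{1-\sigma}\ep^{p-1+\sigma})+O(\ep^\infty)$. This is $o(\ep)$, because at $p=p_c$
\[
p-1+\sigma=1+\frac{p(p-1)}{p+1}>1 .
\]
Therefore $|\cB(t)|\ge c_1\ep$ on this interval. On the other hand, $|\cB(t)|\le n_j^{1/2}\|\phi\|+O(t^{-\infty})$. $\Box$

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Suppose that the theorem is false. Then it fails with $v_*=C_*=l$ and $c_*=1/l$ for every integer $l$. Passing to a subsequence, we obtain an admissible sequence of counterexamples. It therefore suffices to prove the conclusions far enough along any admissible sequence, with a fixed constant in (\ref{life}).

For large $K$, (\ref{H}) holds strictly at $t=1$, by Lemma \ref{lm:one}. While it holds, the potential energy is bounded, and hence so is the $H^1$-norm. We show that (\ref{H}) extends to $t=\ep^{-3}$. By Proposition \ref{pr:apriori}(a), only the bound on $X$ remains to be improved.

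\emph{Step 1: $t\le\Lambda/\ep$.} For $t\le\ep^{-\alpha}$ we use Proposition \ref{pr:fluct}. For larger $t$, take $\varrho=c_0t/4$. Propositions \ref{pr:apriori}(b) and \ref{pr:rad} give
\[
c\ep^2X_j^2\le n_jX_j^2\le C\ep^2\lambda^{-2}.
\]
With (\ref{IMS}), we conclude that
\begin{equation}\label{K0}
X\le K_0/\lambda\qquad\text{for }t\le\min(t_*,\Lambda/\ep),
\end{equation}
where $K_0$ does not depend on $K$ or $\Lambda$.

\emph{Step 2: $t_1:=\Lambda/\ep\le t\le\ep^{-3}$.} Let $0<\eta<1$. By (\ref{K0}) and the H\"older and Gagliardo--Nirenberg inequalities, the $L^2$-norm of $\psi(t_1)$ on any ball of radius $2\eta\ep t_1$ is at most $C(\eta K_0)^\sigma$. By (\ref{Ds}),
\[
\int_{t_1}^{t}\tau^{-1}D_2^{1/2}d\tau\le C\ep/\Lambda .
\]
Apply (\ref{transport}) with a cutoff $\theta$ that equals one on a ball of radius $\eta\ep$ and vanishes outside its double. For every ball $B$ of radius $\eta\ep t$, we get
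\[
\|\psi(t)\|_{L^2(B)}\le\omega_0:=C(\eta K_0)^\sigma+\frac C{\eta\Lambda}.
\]
Take a partition of unity $\sum\tilde\theta_i^2=1$ subordinate to such balls, with $\sum|\nabla\tilde\theta_i|^2\le C(\eta\ep t)^{-2}$. Summing the first inequality of Lemma \ref{lm:wGN}, we find
\[
\int|\psi|^{p_c+1}\le C\omega_0^{4/N}\big(X^2+(\eta\lambda)^{-2}\big).
\]
Pointwise, $|\psi|^{p+1}\le\lambda^\nu(|\psi|^{p_c+1}+\lambda^{-2}|\psi|^2)$. Choose first $\eta$ and then $\Lambda$ so that $\omega_0$ is small. Then $G\ge\frac12X^2-C(\eta\lambda)^{-2}$. By (\ref{upper}), $X\le K_1/\lambda$, where $K_1$ does not depend on $K$.

We now fix $K$ larger than $2K_0$, $2K_1$ and the earlier lower bounds. By continuity, (\ref{H}) holds up to $t_2:=\ep^{-3}$.

\emph{Step 3: $t\ge t_2$.} By (\ref{dia}), (\ref{H}) and (\ref{Ds}),
\[
\|J\psi(t_2)\|^2=4t_2^2(X^2+D_2)\le CK^2\ep^{-2}.
\]
Let $U=\|J\psi\|_{S([t_2,t])}$. Since $|Jf(\psi)|\le C|\psi|^{p-1}|J\psi|$, Strichartz' estimate and (\ref{disp}) give
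\[
U\le\frac{CK}\ep+C\Big(\int_{t_2}^\infty(U/\tau)^\varsigma d\tau\Big)^{1-\sigma}U,\qquad\varsigma=\frac{\sigma(p-1)}{1-\sigma}.
\]
Along the sequence, $\varsigma\to2$. If $U\le2CK/\ep$, the integral is $O(\ep^{2\varsigma-3})=o(1)$. So $U\le2CK/\ep$ as long as the solution exists. The same small factor bounds the $S$-norms of $\psi$ and $\nabla\psi$. Hence $\psi$ is global, and these three norms are finite on $[t_2,\infty)$. By Duhamel's formula, $e^{-it\Delta}\psi(t)$ converges in $\Sigma$.

It remains to prove (\ref{life}); recall that $\lambda=1+4t/|v|$. The upper bound follows from $X\le K/\lambda$ for $t\le t_2$, and from (\ref{disp}) for $t\ge t_2$. By H\"older's inequality, the lower bound holds as soon as a fixed amount of mass lies in $\{r\le C\lambda\}$. For $t\le t_2$ this follows from (\ref{Ds}). For $t\ge t_2$ we have $D_2^{1/2}\le CK/(\ep t)$. So (\ref{transport}), applied to a cutoff at scale $\ep$ around the points $2k_j$, shows that this mass changes by only $O(\ep)$ after $t_2$. $\Box$

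\section{Faster solitons: proof of Theorem \ref{th:sharp}}\label{sec:sharp}

If $C^*$ is large, then $k$ is large and Proposition \ref{pr:coll} applies. The function $R_1+R_2$ is odd in $x_1$, so $\psi$ is odd in $x_1$ by uniqueness. It is global because $p<p_c$. Write $q=q_1=q_2$, and put
\[
u=\mathbf 1_{x_1>0}\,e^{-ikx_1}\psi\in H^1 .
\]
Then $\|u\|=\|q\|$ and
\[
2E(u)=E(\psi)-2k\int\mathrm{sgn}(x_1)\,\sj_1+k^2\|\psi\|^2 .
\]
For odd $H^2$ solutions, integration by parts gives
\[
\frac d{dt}\int_{x_1>0}\sj_1=\int_{x_1=0}|\partial_1\psi|^2\ge0 .
\]
By approximation, $E(u(t))$ is nonincreasing. By (\ref{mid}), $2E(u(1))=\cE(1)+O(\ep^2)$. Lemma \ref{lm:one} and (\ref{scal}) then show that, for large $C^*$ and all $t\ge1$,
\[
E(u(t))\le E(q)+C\ep^2\le-2c_2\nu ,
\]
with $c_2>0$ independent of $p$ and $k$.

In (\ref{GN}) we have $\kappa\le(C\lambda)^\nu$. Fix $\lambda$ so large that $\kappa\lambda^{-2}\le c_2$. Then $\kappa-1\le C'\nu$, and (\ref{GN}) gives $C'\|\nabla u\|^2\ge c_2$. Since $E(u)<0$,
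\[
\tfrac2{p+1}\int|u|^{p+1}\ge\|\nabla u\|^2\ge c_2/C' .\qquad\Box
\]

\section{Appendix}

\noindent{\it Proof of Lemma \ref{lm:wGN}}. For $N\ge3$, H\"older's and Sobolev's inequalities give
\[
\int\theta^2u^{2+4/N}\le n^{2/N}\|\theta u\|_{2N/(N-2)}^2\le Cn^{2/N}Y^2 .
\]
For $N\le2$ we use $\|\nabla(\theta u^2)\|_1\le Cn^{1/2}Y$. If $N=2$, then $\int\theta^2u^4\le C\|\nabla(\theta u^2)\|_1^2$. If $N=1$, then $\int\theta^2u^6\le n\|\theta u^2\|_\infty^2\le n\|(\theta u^2)'\|_1^2$. This proves the first inequality. By H\"older's inequality,
\[
\int\theta^2u^{p+1}\le\Big(\int\theta^2u^{p_c+1}\Big)^{1-\nu/2}n^{\nu/2}\le Cn^\beta Y^{2-\nu}.
\]
Young's inequality gives the second. $\Box$

\end{document}
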